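\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\V}{\mathcal{V}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{exa}[defn]{Example}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\title[Hypoellipticity of tube and corank one structures]{A Characterization of Smooth and Gevrey Microlocal Hypoellipticity for Tube and Corank One Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the microlocal hypoellipticity of a real-analytic locally integrable structure that is of tube type or of corank one. The condition is geometric, and it is the same for $\mathcal{C}^\infty$ and for every Gevrey class of order $s>1$. We deduce that Maire's system is not Gevrey-$s$ hypoelliptic for any $s>1$. We also disprove the conjecture of F. Treves that a real-analytic structure of corank one is hypoelliptic whenever its first integral is open.
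\end{abstract}

\maketitle

\section{Introduction}

Consider a real-analytic locally integrable structure $\V$ of rank $n$ and corank $m$. In suitable local coordinates $(x,t)\in\R^m\times\R^n$ it has the first integrals
\[
Z(x,t)=x+i\phi(x,t),
\]
with $\phi$ real-analytic and $\R^m$-valued, $\phi(0)=0$ and $\mathrm{d}_x\phi(0)=0$. It is spanned by the vector fields $\LL_1,\dots,\LL_n$ determined by $\LL_jZ=0$ and $\LL_jt_k=\delta_{jk}$. The structure is of \emph{tube type} if $\phi=\phi(t)$. We write $G^s$ and $\WF_s$ for the Gevrey class and wave front set of order $s$, and we allow $s=\infty$, with $G^\infty=\mathcal{C}^\infty$ and $\WF_\infty=\WF$. We call $\V$ \emph{$G^s$-hypoelliptic at the origin} if every germ of a distribution $u$ at the origin with $\LL_1u,\dots,\LL_nu\in G^s$ belongs to $G^s$.

When $m=1$, analytic hypoellipticity is equivalent to the openness of $Z$, see \cite{T92}. F. Treves conjectured in 1981 that openness near the origin characterizes smooth hypoellipticity as well (we take the formulation from \cite{BR}, see also \cite{BCP}). For tubes this is a 1980 theorem of H. M. Maire \cite{M}, whose Gevrey counterpart was obtained in 2013 by J. E. Castellanos, P. D. Cordaro and G. Petronilho \cite{CCP}. In 2023, N. Braun Rodrigues, Cordaro and Petronilho \cite{BCP} confirmed the conjecture when $|\mathrm{d}\Im Z|\le C|\mathrm{d}Z\wedge\mathrm{d}\bar Z|$.

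For tubes with $m>1$, M. S. Baouendi and Treves \cite{BT} showed in 1982 that all solutions are microlocally analytic in the direction $\xi_0$ exactly when $\phi\cdot\xi_0$ does not have a local minimum at the origin. This does not settle the other classes. Maire's tube
\begin{equation}\label{eq:maire}
\phi(t)=(-3t_1,\ t_1^3+t_1^4t_2)
\end{equation}
is analytic hypoelliptic, but it is not $G^s$-hypoelliptic for $4\le s\le\infty$, see \cite{M,CCP} and the account in \cite{BR}. The work closest to ours is that of Braun Rodrigues \cite{BR}. A tube satisfies his condition $(\star)$ at $\xi_0\in\mathbb{S}^{m-1}$ if there are a neighborhood $W_0$ of the origin, $C_L>0$ and $1/2\le\theta<1$ such that, for all unit vectors $\omega$ near $\xi_0$,
\begin{equation}
\phi\cdot\omega\ \text{ is open on $W_0$}\quad\text{and}\quad|\phi\cdot\omega|^\theta\le C_L|\nabla(\phi\cdot\omega)|\ \text{ on }W_0.\tag{$\star$}
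\end{equation}
His main theorem derives from $(\star)$ microlocal $G^s$-hypoellipticity at $(0,0,\xi_0,0)$ for $1<s<\infty$, and also for $s=\infty$ if $\theta=1/2$.

We replace $(\star)$ by a necessary and sufficient condition, which we call $(E)$ (Definition \ref{def:E}). Regard $t\mapsto\phi(x,t)\cdot\omega$ as a height function, with parameters $(x,\omega)$ near $(0,\xi_0)$. Condition $(E)$ asks that for each ball about $t=0$ there be a $c>0$ with the following property: from every point near the origin, and for every small $h>0$, one can descend by $ch$ inside the ball without ever rising by $h$ above the starting height.

\begin{thm}\label{thm:main}
Let $\V$ be of tube type or of corank one, and let $\xi_0\in\mathbb{S}^{m-1}$. The following are equivalent:
\begin{enumerate}
\item[\textit{1.}] $\phi$ satisfies $(E)$ at $\xi_0$;
\item[\textit{2.}] for every $s\in(1,\infty]$ and every distribution $u$ near the origin, if $(0,0,\xi_0,0)\notin\WF_s(\LL_ju)$ for $j=1,\dots,n$, then $(0,0,\xi_0,0)\notin\WF_s(u)$;
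\item[\textit{3.}] for some $s\in(1,\infty]$, every continuous function $u$ near the origin with $\LL_1u,\dots,\LL_nu\in G^s$ satisfies $(0,0,\xi_0,0)\notin\WF_s(u)$.
\end{enumerate}
\end{thm}

Thus smooth hypoellipticity and Gevrey hypoellipticity of any order $s>1$ are the same property for these structures. We shall see that $(\star)$ implies $(E)$, so the restriction $\theta=1/2$ in \cite{BR} can be dropped, and that $(E)$ is strictly weaker than $(\star)$. We shall also see that \eqref{eq:maire} is not $G^s$-hypoelliptic for any $s>1$. In corank one, $(E)$ is strictly stronger than openness, so Treves's conjecture is false.

\begin{thm}\label{thm:treves}
The map
\[
Z(x,t_1,t_2)=x+i\,(t_1^3-3xt_1+t_1^4t_2)
\]
is open in a neighborhood of the origin of $\R^3$, but the structure that it defines is not $G^s$-hypoelliptic at the origin for any $s\in(1,\infty]$.
\end{thm}

This polynomial comes from \eqref{eq:maire}, with the variable $x$ in the role of $\xi_1/\xi_2$. Section \ref{sec:maire} contains an explicit singular solution, which can be checked independently of the rest of the paper. We do not treat structures with $m>1$ that are not tubes, and Example \ref{ex:lewy} shows that $(E)$ is not the right condition for them.

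Integration along descending curves in the $t$ variables goes back to Treves \cite{T76} and Maire \cite{M}; see also the escape condition used by M. Derridj and B. Helffer \cite{DH}. As in \cite{BR}, we apply it to a partial F.B.I. transform of the kind introduced in \cite{BT,BCT}. Our curves are allowed to climb, and they depend on the size of the frequency as well as on its direction. To absorb the resulting loss we adapt the window of the transform. For tubes we use a phase of high degree, and in corank one a very narrow Gaussian. Phases of higher degree were studied by S. Berhanu and J. Hounie \cite{BH}, and Gaussians of nonstandard width appear in \cite{Ch,BR}. For the necessity we follow the classical scheme of cutting off exact solutions and applying the uniform boundedness principle.

\section{Preliminaries}

From now on $\V$ is of tube type or of corank one, and $s\in(1,\infty]$ is fixed. In the two cases we have, respectively,
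\[
\LL_j=\partial_{t_j}-i\,\partial_{t_j}\phi\cdot\partial_x,\qquad
\LL_j=\partial_{t_j}-\frac{i\,\partial_{t_j}\phi}{1+i\,\partial_x\phi}\,\partial_x .
\]
The variables dual to $(x,t)$ are $(\xi,\tau)$. The open ball of radius $r$ about the origin, in $\R^m$ or $\R^n$, is $B_r$. The Fourier transform $\widehat v(\xi,t)$ and the pairing $\langle\cdot,\cdot\rangle$ are taken in the first $m$ variables only.

A function $A(\lambda)$, defined for large $\lambda$, is \emph{negligible} if $A=O(e^{-\epsilon\lambda^{1/s}})$ for some $\epsilon>0$ (when $s<\infty$), or if $A=O(\lambda^{-N})$ for all $N$ (when $s=\infty$). Sums and positive powers of negligible functions are negligible, and so are their products with powers of $\lambda$. A function of $\zeta$ is negligible on a cone if it is bounded there by a negligible function of $|\zeta|$. We call $\mu(\lambda)$ \emph{admissible} if $\mu=o(\lambda)$ and $e^{-\mu}$ is negligible.

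\begin{lem}\label{lem:mu}
If $A\ge0$ is negligible and $C>0$, there is an admissible $\mu$ such that $e^{C\mu}A$ is negligible.
\end{lem}
\begin{proof}
Take $\mu=\min\{\lambda^{1/s},-(2C)^{-1}\log A\}$, with $\lambda^{1/2}$ in place of $\lambda^{1/s}$ if $s=\infty$. Then $e^{C\mu}A\le A^{1/2}$.
\end{proof}

We use the following standard facts, see \cite[Chapter 8]{H} and \cite[Chapter 1]{R}.
\begin{enumerate}
\item[(F1)] If $\psi\in G^s_c$ equals $1$ near $p$ and the full Fourier transform of $\psi u$ is negligible on a conic neighborhood of $\zeta$, then $(p,\zeta)\notin\WF_s(u)$. If $\psi\in G^s_c$, $\mathcal{C}$ is a closed cone and $\WF_s(u)$ misses $\operatorname{supp}\psi\times\mathcal{C}$, then this transform is negligible on $\mathcal{C}$.
\item[(F2)] If $P$ is a differential operator with real-analytic coefficients, then $\WF_s(Pu)\subset\WF_s(u)\subset\WF_s(Pu)\cup\operatorname{Char}P$.
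\item[(F3)] If $u\in\mathcal{E}'(\R^N)$ and the interiors of the closed cones $\mathcal{C}_1,\mathcal{C}_2$ cover $\R^N\setminus0$, then $u=u_1+u_2$ with $\WF_s(u_k)\subset\WF_s(u)\cap(\R^N\times\mathcal{C}_k)$. (See \cite[Corollary 8.4.13]{H}; for $s=\infty$ use a pseudodifferential partition of unity.)
\end{enumerate}
The symbol of $\LL_j$ does not vanish where $\tau_j\ne0$, so (F2) gives
\begin{equation}\label{eq:ell}
\WF_s(u)\subset\{\tau=0\}\cup\bigcup_j\WF_s(\LL_ju).
\end{equation}

We say that $v$ is \emph{regular in $t$} if $\WF_s(v)$ contains no point $(0,0,0,\tau)$. Near the origin such a $v$ is a smooth function of $t$ with values in distributions of $x$. In particular, for small $r$ there are $C$ and $N$ such that
\begin{equation}\label{eq:order}
|\langle v(\cdot,t),\varphi\rangle|\le C\sum_{|\alpha|\le N}\sup|\partial^\alpha\varphi|,\qquad\varphi\in\mathcal{C}_c^\infty(B_r),\ |t|\le r.
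\end{equation}

\begin{lem}\label{lem:partial}
Let $v$ be regular in $t$, with $(0,0,\xi_0,\tau)\notin\WF_s(v)$ for all $\tau\in\R^n$. There is an open cone $\Gamma_0\ni\xi_0$ such that, for all small $r$ and all $\chi\in G^s_c(B_r)$, the function $\sup_{|t|\le r}|\widehat{\chi v}(\xi,t)|$ is negligible on $\Gamma_0$.
\end{lem}
\begin{proof}
The closed cone $[0,\infty)\xi_0\times\R^n$ misses $\WF_s(v)$ over the origin. By compactness, $\overline{\Gamma}_0\times\R^n$ misses $\WF_s(v)$ over $B_{2r}\times B_{2r}$ if $\Gamma_0$ and $r$ are small. Apply (F1) to $\chi(x)\chi_1(t)v$, where $\chi_1\in G_c^s(B_{2r})$ equals $1$ near $\overline B_r$, and invert the Fourier transform in $\tau$.
\end{proof}

The hypothesis in statement \textit{2} of Theorem \ref{thm:main} says nothing about the directions $(\xi_0,\tau)$ with $\tau$ away from $0$, and a partial transform does see them. The next lemma removes these directions.

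\begin{lem}\label{lem:reduce}
Suppose that $(0,0,\xi_0,0)\notin\WF_s(\LL_ju)$ for all $j$. There is a $v$, regular in $t$, such that $(0,0,\xi_0,0)\notin\WF_s(u-v)$ and $(0,0,\xi_0,\tau)\notin\WF_s(\LL_jv)$ for all $j$ and $\tau$. If $m=1$, then moreover $\LL_jv\in G^s$ near the origin.
\end{lem}
\begin{proof}
We may assume that $u$ has compact support. Set
\[
\mathcal{C}(\epsilon)=\big\{(\xi,\tau):\xi\ne0,\ |\tau|\le\epsilon|\xi|,\ \big|\xi/|\xi|-\xi_0\big|\le\epsilon\big\},
\]
and fix $\epsilon<1$ such that $\mathcal{C}_1=\mathcal{C}(\epsilon)$ misses every $\WF_s(\LL_ju)$ over the origin. Let $\mathcal{C}_2$ be the closure of the complement of $\mathcal{C}(\epsilon/2)$, and take $v=u_1$ in (F3). Then $v$ is regular in $t$ and $(0,0,\xi_0,0)\notin\WF_s(u_2)$. Since $\LL_jv=\LL_ju-\LL_ju_2$, the fiber of $\WF_s(\LL_jv)$ over the origin lies in $\mathcal{C}_1\cap\mathcal{C}_2$ and in the fiber of $\WF_s(u)$. By \eqref{eq:ell} it therefore lies in
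\[
\big\{\tau=0,\ \epsilon/2\le\big|\xi/|\xi|-\xi_0\big|\le\epsilon\big\}.
\]
This set contains no point $(\xi_0,\tau)$, and it is empty if $m=1$.
\end{proof}

\subsection{First integrals centered at a point}

For $(x,t)$ near the origin and $\omega\in\mathbb{S}^{m-1}$ we define the \emph{height}
\[
Y(t')=Y_{x,t,\omega}(t')=\big(\phi(x,t')-\phi(x,t)\big)\cdot\omega .
\]
We need first integrals $w=w_{x,t}$, functions of a running point $(y,t')$, such that $w(y,t)=y-x$. For a tube we take
\[
w(y,t')=Z(y,t')-Z(x,t)=y-x+i\big(\phi(t')-\phi(t)\big).
\]

In corank one, replacing $\phi(x,t)$ by $-\phi(-x,t)$ exchanges the directions $\pm1$, so in proving Theorem \ref{thm:main} we may assume that $\xi_0=\omega=1$. Let $\mathcal{Z}_t$ be the holomorphic extension of $Z(\cdot,t)$. Since $\mathcal{Z}_0'(0)=1$, we can define
\[
w(y,t')=\mathcal{Z}_t^{-1}\big(\mathcal{Z}_{t'}(y)\big)-x .
\]
These functions are holomorphic in $(y,t')$ and uniformly bounded in a fixed complex neighborhood of the origin. Put $\sigma=1/20$. We work so close to the origin that $\partial_yw$ and the derivative of $\mathcal{Z}_t^{-1}$ differ from $1$ by at most $\sigma$. As $\mathcal{Z}_{t'}(x)=\mathcal{Z}_t(x)+iY(t')$, we obtain
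\begin{equation}\label{eq:w1}
|w(y,t')-(y-x)-iY(t')|\le\sigma\big(|y-x|+|Y(t')|\big).
\end{equation}
The function $w(\cdot,t')$ vanishes at the complex point $y_*=\mathcal{Z}_{t'}^{-1}(\mathcal{Z}_t(x))$. In the same way, for complex $y$,
\begin{equation}\label{eq:w2}
|y_*-x|\le(1+\sigma)|Y(t')|,\qquad|w(y,t')-(y-y_*)|\le\sigma|y-y_*|.
\end{equation}

\section{Wave front sets via a partial F.B.I. transform with an adapted window}

Given an integer $\ell\ge1$, a number $\nu\ge1$ and $\xi\in\R^m$, set
\[
q(w)=\sum_{k=1}^mw_k^{2\ell},\qquad K(w)=e^{-i\xi\cdot w-\nu q(w)},\qquad w\in\mathbb{C}^m .
\]
Let $v$ be regular in $t$, let $r$ be as in \eqref{eq:order}, and let $\chi\in G^s_c(B_r)$ equal $1$ on $B_{r/2}$. Our partial F.B.I. transform is
\[
\mathfrak{F}_\nu[\chi v](t;x,\xi)=\big\langle\chi v(\cdot,t),K(\cdot-x)\big\rangle .
\]

\begin{prop}\label{prop:FBI}
Let $1\le\nu(\lambda)\le\lambda^2$, with $e^{-\nu}$ negligible. Suppose that, for some $\delta>0$ and some open cone $\Gamma\ni\xi_0$, the supremum of $|\mathfrak{F}_{\nu(\lambda)}[\chi v](t;x,\xi)|$ over
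\begin{equation}\label{eq:range}
|x|<\delta,\quad|t|<\delta,\quad\xi\in\Gamma,\quad\lambda/2\le|\xi|\le2\lambda
\end{equation}
is a negligible function of $\lambda$. Then $(0,0,\xi_0,0)\notin\WF_s(v)$.
\end{prop}
\begin{proof}
We may assume $\delta<r$. All bounds below are uniform in $|t|<\delta$. Put
\[
a_\lambda(y)=\frac1I\int_{|x|<\delta}e^{-\nu q(y-x)}\,\mathrm{d}x,\qquad I=\int_{\R^m}e^{-\nu q(x)}\,\mathrm{d}x=\mathrm{Const}\cdot\nu^{-m/2\ell}.
\]
Each derivative of $a_\lambda$ is bounded by a power of $\lambda$. On $B_{\delta/2}$, the function $1-a_\lambda$ and each of its derivatives are $O(\nu^Ce^{-\nu/C})$ for some $C$, hence negligible. Also,
\begin{equation}\label{eq:avg}
\widehat{a_\lambda\chi v}(\eta,t)=\frac1I\int_{|x|<\delta}e^{-ix\cdot\eta}\,\mathfrak{F}_\nu[\chi v](t;x,\eta)\,\mathrm{d}x .
\end{equation}
Let $\psi\in G^s_c(B_{\delta/2})$ equal $1$ near the origin. Choose an open cone $\Gamma'\ni\xi_0$ and $0<\epsilon<1/2$ such that $\xi\in\Gamma'$ and $|\eta-\xi|\le\epsilon|\xi|$ imply $\eta\in\Gamma$. For $\xi\in\Gamma'$ and $\lambda=|\xi|$ write
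\[
\widehat{\psi v}(\xi,t)=\big\langle v(y,t),\psi(y)(1-a_\lambda(y))e^{-iy\cdot\xi}\big\rangle+(2\pi)^{-m}\int\widehat\psi(\xi-\eta)\,\widehat{a_\lambda\chi v}(\eta,t)\,\mathrm{d}\eta .
\]
The first term is negligible by \eqref{eq:order}. The integral over $|\eta-\xi|\le\epsilon\lambda$ is negligible by \eqref{eq:avg} and the hypothesis. On the remaining region, \eqref{eq:order} bounds $\widehat{a_\lambda\chi v}$ by a power of $|\xi-\eta|$, while $\widehat\psi$ is negligible. Thus $\widehat{\psi v}(\xi,t)$ is negligible on $\Gamma'$. Multiply by a $G^s$ cut-off function of $t$, take the Fourier transform in $t$, and apply (F1) on the cone $\{\xi\in\Gamma',\ |\tau|<|\xi|\}$.
\end{proof}

To move the transform along a curve, fix $(x,t)$, let $w=w_{x,t}$, and put
\[
\mathcal{K}(y,t')=K(w(y,t'))\det\partial_yw(y,t').
\]
Then $\partial_{t'_j}\langle\chi v,\mathcal{K}\rangle=\langle\LL_j(\chi v),\mathcal{K}\rangle$. For a tube this follows by integrating by parts, because $\det\partial_yw=1$ and $\LL_j\mathcal{K}=0$. In corank one it follows from
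\[
\partial_{t'_j}\mathcal{K}=\partial_y\big(K(w)\,\partial_{t'_j}w\big),\qquad\LL_j=\partial_{t'_j}-(\partial_{t'_j}w/\partial_yw)\,\partial_y .
\]
Since $\mathcal{K}(y,t)=K(y-x)$, every polygonal curve $\gamma$ in $B_r$ from $t$ to a point $t_*$ gives
\begin{equation}\label{eq:path}
\mathfrak{F}_\nu[\chi v](t;x,\xi)=\langle v,\chi\mathcal{K}\rangle\big|_{t'=t_*}-\sum_{j=1}^n\int_\gamma\Big(\langle v,(\LL_j\chi)\mathcal{K}\rangle+\langle\chi\LL_jv,\mathcal{K}\rangle\Big)\,\mathrm{d}t'_j .
\end{equation}
We call the three pairings on the right the \emph{endpoint term}, the \emph{cut-off term} and the \emph{source term}.

\section{Microlocal hypoellipticity}

\begin{defn}\label{def:E}
The map $\phi$ satisfies condition $(E)$ at $\xi_0\in\mathbb{S}^{m-1}$ if for every small $\rho>0$ there are $c\in(0,1]$ and $\delta\in(0,\rho)$ with the following property. Whenever $\omega\in\mathbb{S}^{m-1}$ and
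\begin{equation}\label{eq:data}
|x|<\delta,\quad|t|<\delta,\quad|\omega-\xi_0|<\delta,\quad0<h<\delta,
\end{equation}
there is a continuous curve $\gamma:[0,1]\to B_\rho$ such that
\[
\gamma(0)=t,\qquad Y_{x,t,\omega}<h\ \text{ on }\gamma,\qquad Y_{x,t,\omega}(\gamma(1))\le-ch .
\]
\end{defn}

The definition restricts neither the length of the curves nor the dependence of $c$ on $\rho$. Both can be controlled.

\begin{prop}\label{prop:curves}
Suppose that $(E)$ holds at $\xi_0$.
\begin{enumerate}
\item There is an $M>0$ such that one can take $c=\rho^M$ for all small $\rho$.
\item Let $\rho,c,\delta$ be as in Definition \ref{def:E}. There is a $C$ such that, for all data \eqref{eq:data}, some polygonal curve $\gamma$ in $B_\rho$ of length at most $Ch^{-n}$ joins $t$ to a point $t_*$, with
\[
-ch\le Y\le2h\ \text{ on }\gamma,\qquad Y(t_*)=-ch .
\]
\end{enumerate}
\end{prop}
\begin{proof}
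(1) We use two properties of the o-minimal structure $\R_{\mathrm{an}}$ of globally subanalytic sets, see \cite{DM}. First, a definable family of sets is definably trivial over each piece of a finite definable partition of the parameter space. Since a definable set has finitely many components, all definable, the relation ``two points lie in the same component of a member of the family'' is definable. Second, a positive definable function of $\rho$ exceeds some power $\rho^M$ for all small $\rho>0$.

The restriction of $\phi$ to a compact cube is definable. A curve as in Definition \ref{def:E} exists if and only if the component of $t$ in the open set $\{t'\in B_\rho:Y(t')<h\}$ meets $\{Y\le-ch\}$. Hence the set of pairs $(\rho,c)$ for which a suitable $\delta$ exists is definable. The supremum of these $c$ is then a positive definable function of $\rho$. Since $c$ can always be decreased, (1) follows.

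(2) Let $\Lambda\ge1$ be a Lipschitz constant for $\phi$. Take a curve as in Definition \ref{def:E}. Among the finite sequences of its points that lead from its initial point to its final point in steps shorter than $h/\Lambda$, choose one with the fewest terms. Nonconsecutive terms are at least $h/\Lambda$ apart, so there are $O(h^{-n})$ terms. The polygon through them lies in $B_\rho$, and $Y<2h$ on it. Stop it at the first point where $Y=-ch$.
\end{proof}

We now prove Theorem \ref{thm:main}. The implication \textit{2.} $\Rightarrow$ \textit{3.} is trivial. For \textit{1.} $\Rightarrow$ \textit{2.}, let $v$ be given by Lemma \ref{lem:reduce} and put $f_j=\LL_jv$. Fix $r$ so small that \eqref{eq:order} holds for $v$, that Lemma \ref{lem:partial} holds for all the $f_j$ with one cone $\Gamma_0$, and, if $m=1$, that $f_j\in G^s(B_{2r}\times B_{2r})$. Fix $\chi\in G_c^s(B_r)$ equal to $1$ on $B_{r/2}$. It suffices to verify the hypothesis of Proposition \ref{prop:FBI}. In the next two proofs $\lambda$ is large, and $\mu=\mu(\lambda)$ is an admissible function that is chosen at the end.

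\begin{proof}[Proof of \textit{1.} $\Rightarrow$ \textit{2.} for tubes]
Choose $\ell$ with $2\ell>M$, where $M$ is given by Proposition \ref{prop:curves}, and take $\nu=\mu$. By Young's inequality there are $a,b>0$ such that
\begin{equation}\label{eq:q}
\Re q(w)\ge2a|\Re w|^{2\ell}-b|\Im w|^{2\ell},\qquad w\in\mathbb{C}^m .
\end{equation}
Put $\beta=a(r/4)^{2\ell}$, and let $\Lambda$ be a Lipschitz constant for $\phi$. Because $2\ell>M$, we can fix $\rho<r$ so small that $(E)$ holds with $c=\rho^M$ and
\[
2\Lambda\rho\le1,\qquad b(2\Lambda\rho)^{2\ell}\le c\beta/4 .
\]
Take a corresponding $\delta<r/4$. Let $\Gamma\ni\xi_0$ be an open cone with $\overline\Gamma\setminus0\subset\Gamma_0$ whose unit vectors are at distance less than $\delta$ from $\xi_0$.

Given $(x,t,\xi)$ as in \eqref{eq:range}, put
\[
\omega=\xi/|\xi|,\qquad h=\beta\mu/(2|\xi|).
\]
For large $\lambda$ we have $1/\lambda\le h<\delta$. Let $\gamma$ be the curve of Proposition \ref{prop:curves}. Its length is $O(\lambda^n)$, so it is enough to show that the three terms in \eqref{eq:path} are uniformly negligible. For $t'\in\gamma$ and real $y$ we have $|\Im w|\le2\Lambda\rho$, so \eqref{eq:q} gives
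\[
\log|\mathcal{K}(y,t')|\le|\xi|Y(t')-2a\mu|y-x|^{2\ell}+c\beta\mu/4 .
\]
Here $|\xi|Y(t')\le\beta\mu$ and $|\xi|Y(t_*)=-c\beta\mu/2$. Hence $|\mathcal{K}|\le e^{-c\beta\mu/4}$ at $t'=t_*$. On the support of $\LL_j\chi$ we have $|y-x|\ge r/4$, and hence $|\mathcal{K}|\le e^{-\beta\mu/2}$. Each $y$-derivative of $\mathcal{K}$ costs a factor $O(\lambda)$. By \eqref{eq:order}, the endpoint and cut-off terms are negligible.

For the source term let $g(y)=e^{-\mu q(w(y,t'))}$. Shifting the domain of integration to $\R^m-i\zeta/|\zeta|$, where $|\Im w|\le2$, we obtain from \eqref{eq:q}
\[
|\widehat g(\zeta)|\le Ce^{4^\ell b\mu-|\zeta|}.
\]
Therefore
\[
|\langle\chi f_j,\mathcal{K}\rangle|\le e^{\beta\mu}\,|\widehat{g\chi f_j}(\xi,t')|\le Ce^{(\beta+4^\ell b)\mu}\int e^{-|\xi-\eta|}\,|\widehat{\chi f_j}(\eta,t')|\,\mathrm{d}\eta .
\]
The function $\widehat{\chi f_j}$ is polynomially bounded, and it is negligible on $\Gamma_0$. Splitting the last integral at $|\eta-\xi|=\epsilon|\xi|$, with $\epsilon$ small, we bound it by a negligible function $A(\lambda)$ that does not depend on $\mu$. By Lemma \ref{lem:mu} we can choose $\mu$ so that $e^{(\beta+4^\ell b)\mu}A$ is negligible.
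\end{proof}

\begin{proof}[Proof of \textit{1.} $\Rightarrow$ \textit{2.} in corank one]
Recall that $\xi_0=1$. Take $\rho=r$, and let $c$ and $\delta<r/4$ be given by $(E)$. Put $\ell=1$, $\Gamma=(0,\infty)$ and
\[
d=\frac\mu\lambda,\qquad h=\frac dc,\qquad\nu=\frac{\lambda^2}{16\mu}.
\]
For large $\lambda$ we have $1/\lambda\le h<\delta$ and $\lambda\le\nu\le\lambda^2$. Moreover $h\to0$ and $\nu/\mu\to\infty$.

We first estimate $K$. Suppose that $|w-X_1-iX_2|\le\sigma(|X_1|+|X_2|)$, with $X_1,X_2$ real. Then
\[
\Im w\le X_2+\sigma(|X_1|+|X_2|),\qquad\Re w^2\ge X_1^2/2-2X_2^2 .
\]
Since $\sigma\xi|X_1|\le\sigma^2\xi^2/\nu+\nu X_1^2/4$, it follows that
\[
\log|K(w)|\le\xi(X_2+\sigma|X_2|)+2\nu X_2^2+\sigma^2\xi^2/\nu-\nu X_1^2/4 .
\]
For $\lambda/2\le\xi\le2\lambda$ this yields, with $C_1$ depending only on $c$,
\begin{align}
\log|K(w)|&\le\big(-\tfrac{19}{40}+\tfrac18+\tfrac4{25}\big)\mu\le-\mu/6&&\text{if }X_2=-d,\label{eq:K1}\\
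\log|K(w)|&\le C_1\mu-\nu X_1^2/4&&\text{if }|X_2|\le3h.\label{eq:K2}
\end{align}

Given $(x,t,\xi)$ as in \eqref{eq:range}, let $\gamma$ be the curve of Proposition \ref{prop:curves}. Its length is again $O(\lambda^n)$. By \eqref{eq:w1}, the estimates above apply for real $y$ with $X_1=y-x$ and $X_2=Y(t')$. Each $y$-derivative of $\mathcal{K}$ costs a factor $O(\lambda^2)$. Since $Y(t_*)=-d$, the endpoint term is negligible by \eqref{eq:order} and \eqref{eq:K1}. Since $|X_1|\ge r/4$ on the support of $\LL_j\chi$, the cut-off term is negligible by \eqref{eq:order} and \eqref{eq:K2}.

For the source term, fix $t'\in\gamma$ and consider the entire function
\[
g(y)=\frac1{2\pi}\int_{|\eta|\le c\lambda/48}e^{iy\eta}\,\widehat{\chi f_j}(\eta,t')\,\mathrm{d}\eta .
\]
As $\chi f_j\in G^s$, we have $|\chi f_j-g|\le A(\lambda)$ on $\R$, with $A$ negligible and independent of $t'$ and $\mu$. By \eqref{eq:K2},
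\[
\Big|\langle\chi f_j,\mathcal{K}\rangle-\int_{-r}^rg\,\mathcal{K}\,\mathrm{d}y\Big|\le Ce^{C_1\mu}A(\lambda).
\]
We replace $[-r,r]$ by the other three sides of the rectangle whose opposite side lies on the line $\Im y=\Im y_*-d$. By \eqref{eq:w2} we have $|y_*-x|\le3h$. So $|\Im y|\le4h$ on the rectangle, and there
\[
|g|\le Ce^{4hc\lambda/48}=Ce^{\mu/12}.
\]
By \eqref{eq:w2} again, we may now take $X_1+iX_2=y-y_*$. On the horizontal side $X_2=-d$, so $|g\mathcal{K}|\le Ce^{-\mu/12}$ by \eqref{eq:K1}. On the vertical sides $|X_1|\ge r/4$ and $|X_2|\le3h$, so $g\mathcal{K}$ is negligible by \eqref{eq:K2}. Finally, we use Lemma \ref{lem:mu} to choose $\mu$ so that $e^{C_1\mu}A$ is negligible.
\end{proof}

\begin{proof}[Proof of \textit{3.} $\Rightarrow$ \textit{1.}]
Suppose that $(E)$ fails, and let $s\in(1,\infty]$ be arbitrary. If the property in Definition \ref{def:E} fails for one radius, it fails for all smaller ones, so we may fix a small $\rho$ for which it fails. Taking $c=\delta=1/k$, with $k$ large, we obtain $x_k\to0$, $t_k\to0$, $\omega_k\to\xi_0$ and $h_k\to0$ with the following property. If $Y_k=Y_{x_k,t_k,\omega_k}$, and $\Omega_k$ is the component of $t_k$ in $\{t\in B_\rho:Y_k(t)<h_k\}$, then
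\begin{equation}\label{eq:trap}
Y_k>-h_k/k\quad\text{on }\Omega_k .
\end{equation}
Put $w_k=w_{x_k,t_k}$ and
\[
N_k=\begin{cases}\lceil h_k^{-1/(s-1)}\rceil,&s<\infty,\\ \lceil\log(1/h_k)\rceil,&s=\infty,\end{cases}\qquad d_k=\frac{4h_k}k,\qquad\lambda_k=\frac{N_k}{d_k}.
\]
If $s<\infty$ then $N_k^s\le C\lambda_k/k$, and if $s=\infty$ then $N_k\le1+\log\lambda_k$. In both cases,
\begin{equation}\label{eq:notneg}
3^{N_k}\lambda_k^2A(\lambda_k)\to0\quad\text{for every negligible }A .
\end{equation}
We call a sequence of functions \emph{$G^s$-bounded} if their derivatives of order $\alpha$ are bounded by $C^{|\alpha|+1}\alpha!^s$ (by $C_\alpha$ if $s=\infty$), independently of $k$. This property is preserved by products, by differentiation, and by composition with real-analytic maps that have uniformly bounded holomorphic extensions.

\smallskip
\emph{Step 1: cut-off functions.} There are $g_k:\R\to[0,1]$, equal to $1$ on $(-\infty,h_k/3]$ and to $0$ on $[2h_k/3,\infty)$, such that $e^{-\kappa_kN_k}g_k$ is $G^s$-bounded whenever $\kappa_k\to\infty$. For $s=\infty$, rescale a fixed smooth function. For $s<\infty$, let $e(y)=\exp(-y^{-1/(s-1)})$ for $y>0$ and $e(y)=0$ otherwise. This function belongs to $G^s$. Set
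\[
g_k(y)=\frac1{I_k}\int_y^\infty e(y'-h_k/3)\,e(2h_k/3-y')\,\mathrm{d}y',
\]
where $I_k$ is the integral over $\R$. Then $I_kg_k$ is $G^s$-bounded, and $I_k\ge(h_k/9)\,e(h_k/9)^2\ge\exp(-CN_k)$.

Define $\theta_k=g_k(Y_k)$ on $\Omega_k$ and $\theta_k=0$ on $B_\rho\setminus\Omega_k$. Since $Y_k=h_k$ on $B_\rho\cap\partial\Omega_k$, the function $\theta_k$ vanishes near that set. So $e^{-\kappa_kN_k}\theta_k$ is $G^s$-bounded on $B_\rho$ whenever $\kappa_k\to\infty$.

\smallskip
\emph{Step 2: approximate solutions.} On $B_\rho\times B_\rho$ put $u_k=3^{-N_k}\chi_k(y)\theta_k(t)F_k(y,t)$, understood as $0$ for $t\notin\Omega_k$, where
\[
\begin{array}{lll}
\chi_k=1,&F_k=e^{i\lambda_k\omega_k\cdot w_k}&\text{for a tube},\\[2pt]
\chi_k(y)=g_k(y-x_k)g_k(x_k-y),\quad&F_k=(1-iw_k/d_k)^{-N_k}\quad&\text{in corank one}.
\end{array}
\]
We claim that $|u_k|\le1$ and that $\LL_ju_k$ is $G^s$-bounded.

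Let $t\in\Omega_k$, so that $Y_k>-d_k/4$ by \eqref{eq:trap}. For a tube, $|F_k|=e^{-\lambda_kY_k}\le e^{N_k/4}$. In corank one, $Y_k+d_k\ge|Y_k|+d_k/2$, so \eqref{eq:w1} gives
\begin{equation}\label{eq:pole}
|w_k+id_k|\ge\tfrac1{\sqrt2}\big(|y-x_k|+|Y_k|+\tfrac{d_k}2\big)-\sigma\big(|y-x_k|+|Y_k|\big)\ge\tfrac13\big(|y-x_k|+|Y_k|+d_k\big).
\end{equation}
Thus $|F_k|\le3^{N_k}$ in both cases, and $|u_k|\le1$.

Let $S_k$ be the support of $\mathrm{d}(\chi_k\theta_k)$. For a tube, $Y_k\ge h_k/3$ on $S_k$. In corank one, $|w_k+id_k|\ge h_k/9$ on $S_k$, by \eqref{eq:pole}. The $w_k$ are uniformly Lipschitz in the complex domain. So there is an $\epsilon>0$ such that, on the complex $\epsilon h_k$-neighborhood of $S_k$, we have respectively
\[
|F_k|\le e^{-\lambda_kh_k/4}=e^{-kN_k/16},\qquad|F_k|\le(10d_k/h_k)^{N_k}=(40/k)^{N_k}.
\]
In both cases $|F_k|\le e^{-2\kappa_kN_k}$ there, with $1\le\kappa_k\to\infty$. By Cauchy's inequalities,
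\[
e^{\kappa_kN_k}|\partial^\alpha F_k|\le\alpha!\,(C/h_k)^{|\alpha|}e^{-\kappa_kN_k}\quad\text{on }S_k .
\]
If $s<\infty$, then $h_k^{-l}e^{-N_k}\le N_k^{(s-1)l}e^{-N_k}\le C^l\,l!^{s-1}$ for all $l\ge0$. If $s=\infty$, then $h_k^{-l}e^{-\kappa_kN_k}\le h_k^{\kappa_k-l}$, which is bounded in $k$. Hence $e^{\kappa_kN_k}F_k$ is $G^s$-bounded on $S_k$. As $\LL_jF_k=0$, Step 1 shows that
\[
\LL_ju_k=3^{-N_k}\big(e^{\kappa_kN_k}F_k\big)\,\LL_j\big(e^{-\kappa_kN_k}\chi_k\theta_k\big)
\]
is $G^s$-bounded.

\smallskip
\emph{Step 3: a lower bound.} Let $0\le\psi\in G^s_c(B_\rho)$ equal $1$ near the origin. We claim that, for large $k$,
\begin{equation}\label{eq:lower}
|\widehat{\psi u_k}(\lambda_k\omega_k,t_k)|\ge3^{-N_k}\lambda_k^{-1}.
\end{equation}
Recall that $\theta_k(t_k)=1$ and $w_k(y,t_k)=y-x_k$. For a tube, the left-hand side equals $3^{-N_k}\int\psi$. In corank one we drop the index $k$ from $N,d,h,\lambda$, and use
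\[
(1-iX/d)^{-N}=\frac{d^N}{(N-1)!}\int_0^\infty e^{iX\eta}\eta^{N-1}e^{-d\eta}\,\mathrm{d}\eta .
\]
The Fourier transform of this function at $\lambda=N/d$ is $2\pi d\,N^Ne^{-N}/N!$. This is at least $2d/\sqrt N$, since $N!\le N^{N+1/2}e^{1-N}$. For large $k$ we have $\psi\chi_k=\chi_k$, and inserting this factor changes the transform by at most
\[
\int_{|X|\ge h/3}(d/|X|)^N\,\mathrm{d}X=\frac{2d}{N-1}\Big(\frac{12}k\Big)^{N-1}\le\frac d{\sqrt N}.
\]
As $d/\sqrt N\ge1/\lambda$, \eqref{eq:lower} follows.

\smallskip
\emph{Step 4: a singular solution.} For $b=(b_k)\in\ell^1$, Step 2 shows that $u^b=\sum b_ku_k$ is continuous and that $\LL_ju^b\in G^s$. For each integer $l>1/\rho$ choose $\psi_l\in G^s_c(B_{1/l})$ as in Step 3, and consider the continuous linear forms
\[
T_{l,k}(b)=3^{N_k}\lambda_k^2\,\widehat{\psi_lu^b}(\lambda_k\omega_k,t_k)
\]
on $\ell^1$. For fixed $l$, \eqref{eq:lower} gives $\|T_{l,k}\|\ge\lambda_k$ for large $k$. By the Banach--Steinhaus theorem, the set of $b$ with $\sup_k|T_{l,k}(b)|=\infty$ is residual. Hence some $b$ has this property for all $l$. If $(0,0,\xi_0,0)$ were not in $\WF_s(u^b)$, then by \eqref{eq:ell} Lemma \ref{lem:partial} would apply to $u^b$. Together with \eqref{eq:notneg} it would give $T_{l,k}(b)\to0$ as $k\to\infty$, for large $l$. This is a contradiction, so statement \textit{3} fails for every $s$.
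\end{proof}

\begin{cor}\label{cor:local}
Let $\V$ be of tube type or of corank one, and let $s\in(1,\infty]$. Then $\V$ is $G^s$-hypoelliptic at the origin if and only if $(E)$ holds at every $\xi_0\in\mathbb{S}^{m-1}$.
\end{cor}
\begin{proof}
Hypoellipticity implies statement \textit{3} of Theorem \ref{thm:main} for every $\xi_0$. The converse follows from statement \textit{2} and \eqref{eq:ell}.
\end{proof}

\begin{cor}
If a tube satisfies $(\star)$ at $\xi_0$, with any $\theta<1$, then it satisfies $(E)$ at $\xi_0$. Hence statement \textit{2} of Theorem \ref{thm:main} holds, including the case $s=\infty$.
\end{cor}
\begin{proof}
Let $\Phi=\phi\cdot\omega$ and $c_0=(1-\theta)/C_L$. Where $\Phi\ne0$, the function $\operatorname{sgn}(\Phi)|\Phi|^{1-\theta}$ decreases at rate at least $c_0$ along the flow of $-\nabla\Phi/|\nabla\Phi|$. Given $B_\rho\subset W_0$, put $d_0=(c_0\rho/4)^{1/(1-\theta)}$, and take $\delta<\min\{\rho/4,d_0/2\}$ so small that $|\phi|<d_0/2$ on $B_\delta$ and $(\star)$ holds for $|\omega-\xi_0|<\delta$.

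As in \cite{BR}, we build the curve from at most three pieces. If $\Phi(t)>0$, the flow reaches a zero of $\Phi$ within length $\rho/4$. From a zero of $\Phi$, openness provides a segment shorter than $\rho/4$, on which $\Phi<h$, leading to a point where $\Phi<0$. From a point where $\Phi<0$, flowing for length $\rho/4$ leads to $\Phi\le-d_0$. The curve stays in $B_\rho\cap\{Y<h\}$ and descends by at least $d_0/2>h$.
\end{proof}

\subsection{Maire's example and Treves's conjecture}\label{sec:maire}

For an integer $p\ge3$ let
\[
P(a,t)=t_1^3-3at_1+t_1^pt_2 .
\]
We consider the tube $\phi(t)=(-3t_1,t_1^3+t_1^pt_2)$ and the corank one structure $\phi(x,t)=P(x,t)$. For the tube, $\phi\cdot\omega=\omega_2P(\omega_1/\omega_2,t)$, and only the directions $(0,\pm1)$ are characteristic at the origin. Also $P(a,-t_1,(-1)^{p+1}t_2)=-P(a,t)$. Therefore each of the two structures is $G^s$-hypoelliptic at the origin if and only if the height functions $P(a,\cdot)$, with $a$ near $0$, have the property in Definition \ref{def:E}.

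\begin{prop}\label{prop:p4}
If $p\ge4$, neither structure is $G^s$-hypoelliptic at the origin for any $s\in(1,\infty]$. In particular this applies to Maire's tube \eqref{eq:maire}.
\end{prop}
\begin{proof}
Take $\rho<1$, $a=\epsilon^2$, the starting point $(\epsilon,0)$ and $h=\epsilon^3$. The height is
\[
Y(t)=(t_1-\epsilon)^2(t_1+2\epsilon)+t_1^pt_2 .
\]
For small $\epsilon$ it exceeds $h$ at the points of $B_\rho$ with $t_1=0$ or $t_1=2\epsilon$. A curve on which $Y<h$ is therefore confined to $0<t_1<2\epsilon$, where $Y\ge-2^p\epsilon^{p-3}h$. Letting $\epsilon\to0$, we see that $(E)$ fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:treves}]
Only the openness remains to be proved. With $p=4$, the function $P(x,\cdot)$ has critical points only when $x=0$ and $t_1=0$. There it equals $t_1^3(1+t_1t_2)$ and changes sign. So $P(x,\cdot)$ never has a local extremum. Given $(x,t)$, every ball about $t$ thus contains points $t^\pm$ with $P(x,t^-)<P(x,t)<P(x,t^+)$. By continuity in $x$ and the intermediate value theorem, $Z$ maps every neighborhood of $(x,t)$ onto a neighborhood of $Z(x,t)$.
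\end{proof}

\begin{exa}
Here is an explicit singular solution for Theorem \ref{thm:treves}, with $s=\infty$. Let $\psi\in\mathcal{C}_c^\infty((-\frac12,\frac12))$ satisfy $0\le\psi\le1$ and equal $1$ on $[-\frac14,\frac14]$. For $\epsilon=4^{-k}$, $k\ge2$, put
\begin{align*}
\psi_k&=\psi\Big(\frac{x-\epsilon^2}{\epsilon^3}\Big)\psi\Big(\frac{t_1-\epsilon}\epsilon\Big),\\
D_k&=Z-\epsilon^2+2i\epsilon^3+7i\epsilon^4=(x-\epsilon^2)(1-3it_1)+i\big[(t_1-\epsilon)^2(t_1+2\epsilon)+t_1^4t_2+7\epsilon^4\big].
\end{align*}
The $\psi_k$ have disjoint supports. The modulus of $D_k$ is at least $|x-\epsilon^2|$, and at least the bracket divided by $|1-3it_1|$. So for $|t_2|<1$ we have $|D_k|\ge\epsilon^4$ on $\operatorname{supp}\psi_k$, and $|D_k|\ge\epsilon^3/10$ on $\operatorname{supp}\mathrm{d}\psi_k$. Hence
\[
u=\sum_{k\ge2}\psi_k\,(\epsilon^4/D_k)^k
\]
is bounded, and $\LL_ju=\sum_k(\LL_j\psi_k)(\epsilon^4/D_k)^k$ in the sense of distributions. The derivatives of order $l$ of the $k$-th term of this series are $O(k^l(10\epsilon)^k\epsilon^{-3l-3})$, so $\LL_ju$ is smooth. On the other hand, $|\partial_xu(\epsilon^2,\epsilon,0)|\ge k\,7^{-k-1}256^k\to\infty$. Thus $u$ is not $\mathcal{C}^1$ in any neighborhood of the origin.
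\end{exa}

\subsection{Further examples}

\begin{exa}
For $p=3$, both structures of Section \ref{sec:maire} are $G^s$-hypoelliptic at the origin for all $s\in(1,\infty]$. Here $P=(1+t_2)t_1^3-3at_1$. Fix $\rho<1/2$, take $\delta$ much smaller than $\rho^3$, and put $\epsilon=(\max\{a,0\}/(1+t_2))^{1/2}$. As a function of $t_1$, $P$ increases outside $[-\epsilon,\epsilon]$, and on that interval it decreases by $4(1+t_2)\epsilon^3\le5\epsilon^3$.

If $h>5\epsilon^3$ or $t_1\le-\epsilon$, decrease $t_1$ to $-\rho/2$. This curve rises by less than $h$ and descends by at least $\rho^3/16>h$. Otherwise, move $t_1$ to $\epsilon$, which does not increase $P$, and then decrease $t_2$ by $\rho/2$. This curve descends by at least $\rho\epsilon^3/2\ge\rho h/10$. So $(E)$ holds.

At $a=\epsilon^2$ and $t=(\epsilon,0)$ we have $|P|=2\epsilon^3$, $|\nabla_tP|=\epsilon^3$ and $|\partial_aP|=3\epsilon$. Hence the tube does not satisfy $(\star)$ at $(0,1)$ for any $\theta<1$, and the corank one structure does not satisfy $|\mathrm{d}\Im Z|\le C|\mathrm{d}Z\wedge\mathrm{d}\bar Z|$.
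\end{exa}

\begin{exa}\label{ex:lewy}
The assumption on $\V$ in Theorem \ref{thm:main} cannot be omitted. Let $n=1$, $m=2$ and $\phi=(t,\,3x_1^2-t^2)$. For $\omega$ near $\xi_0=(0,1)$ the height is uniformly concave in $t$, so $(E)$ holds at $\xi_0$. However,
\[
u=(-iZ_2-2Z_1^2)^{1/2}=\big(x_1^2+t^2-i(x_2+4x_1t)\big)^{1/2}
\]
is a continuous solution of $\LL_1u=0$ that is not smooth at the origin. The only characteristic directions there are $(\pm\xi_0,0)$, and $u$ extends holomorphically to $\Im x_2>0$. Hence $(0,0,\xi_0,0)\in\WF(u)$.
\end{exa}

\begin{thebibliography}{99}

\bibitem{BCT} M. S. Baouendi, C. H. Chang and F. Treves, \emph{Microlocal hypo-analyticity and extension of CR functions}, J. Differential Geom. 18 (1983), 331--391.

\bibitem{BT} M. S. Baouendi and F. Treves, \emph{A microlocal version of Bochner's tube theorem}, Indiana Univ. Math. J. 31 (1982), 885--895.

\bibitem{BH} S. Berhanu and J. Hounie, \emph{A class of FBI transforms}, Comm. Partial Differential Equations 37 (2012), 38--57.

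\bibitem{BR} N. Braun Rodrigues, \emph{Smooth and Gevrey microlocal hypoellipticity for a class of hypocomplex tube structures}, arXiv:2311.14547.

\bibitem{BCP} N. Braun Rodrigues, P. D. Cordaro and G. Petronilho, \emph{Hypoellipticity for certain systems of complex vector fields}, J. Differential Equations 375 (2023), 237--249.

\bibitem{CCP} J. E. Castellanos, P. D. Cordaro and G. Petronilho, \emph{Gevrey vectors in involutive tube structures and Gevrey regularity for the solutions to certain classes of semilinear systems}, J. Anal. Math. 119 (2013), 333--364.

\bibitem{Ch} M. Christ, \emph{Intermediate optimal Gevrey exponents occur}, Comm. Partial Differential Equations 22 (1997), 359--379.

\bibitem{DH} M. Derridj and B. Helffer, \emph{Subelliptic estimates for some systems of complex vector fields: quasihomogeneous case}, arXiv:math/0611926.

\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

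\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{M} H. M. Maire, \emph{Hypoelliptic overdetermined systems of partial differential equations}, Comm. Partial Differential Equations 5 (1980), 331--380.

\bibitem{R} L. Rodino, \emph{Linear Partial Differential Operators in Gevrey Spaces}, World Scientific, 1993.

\bibitem{T76} F. Treves, \emph{Study of a model in the theory of complexes of pseudodifferential operators}, Ann. of Math. (2) 104 (1976), 269--324.

\bibitem{T92} F. Treves, \emph{Hypo-Analytic Structures: Local Theory}, Princeton University Press, 1992.

\end{thebibliography}

\end{document}
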